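\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Bin{\operatorname{Bin}}
\newcommand\R{\mathbb R}
\newcommand\cZ{\mathcal Z}
\newcommand\cD{\mathcal D}
\newcommand\cR{\mathcal R}
\newcommand\cA{\mathcal A}
\newcommand\cI{\mathcal I}
\newcommand\be{\mathbf e}
\newcommand\bx{\mathbf x}
\newcommand\bX{\mathbf X}
\newcommand\bY{\mathbf Y}
\newcommand\dd{\,\mathrm d}
\newcommand\dto{\overset{\mathrm d}{\longrightarrow}}
\newcommand\pto{\overset{\mathrm p}{\longrightarrow}}
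\newcommand\step[1]{\smallskip\noindent\emph{Step #1.} }
\renewcommand\labelenumi{\textup{(\roman{enumi})}}

\title[Asymmetric $U$-statistics of growing order]
{Asymmetric $U$-statistics of growing order:
Tracy--Widom fluctuations and the deletion channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study asymmetric $U$-statistics with random product kernels whose order
$m$ grows with the sample size $n$. The basic case is the number of
occurrences of a typical word as a subsequence of a random text. The
fluctuations are normal for $m=o(n^{2/3})$, follow the KPZ equation for
$m\asymp n^{2/3}$, and are Tracy--Widom in a polynomial range beyond that.
First passage times undergo the same transition.

As an application, i.i.d.\ input on $q$ letters carries
$(1+o(1))(q-1)^2(1-d)^3/12$ nats per letter through the deletion channel as
the deletion probability $d$ tends to $1$.
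\end{abstract}

\maketitle

\section{Introduction}

Take two independent sequences of i.i.d.\ random variables, a \emph{text}
$X,X_1,X_2,\dots$ and a \emph{pattern} $Y,Y_1,Y_2,\dots$, with values in
standard Borel spaces $S$ and $S'$. For a measurable function
$h:S\times S'\to[0,\infty)$ and $0\le m\le n$, put
\begin{equation}\label{U}
U_{n,m}:=\sum_{1\le i_1<\dots<i_m\le n}\ \prod_{j=1}^m h(X_{i_j},Y_j),
\qquad W=W_{n,m}:=U_{n,m}\Big/\binom nm .
\end{equation}
Once the pattern is fixed, $U_{n,m}$ is an asymmetric $U$-statistic of order
$m$ in the sense of Janson \cite{Janson}. We assume throughout that $h(X,Y)$
has finite moments of all orders, that $\chi:=\Var h(X,Y)>0$, and that
\begin{equation}\label{bal}
\E h(u,Y)=\E h(X,v)=1\qquad\text{for all }u\in S,\ v\in S'.
\end{equation}

\begin{remark}\label{Rword}
Let $X$ and $Y$ have the same distribution $(p_v)$ on a finite alphabet
$\cA$, with $|\cA|\ge2$ and all $p_v>0$. Take
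$h(u,v):=\mathbf 1\{u=v\}/p_v$. Then \eqref{bal} holds and $\chi=|\cA|-1$.
Here $W$ is the number of occurrences of the word $Y_1\dotsm Y_m$ as a
subsequence of $X_1\dotsm X_n$, divided by its expectation given the word.
\end{remark}

For fixed order, \cite{Janson} gives a functional central limit theorem for
asymmetric $U$-statistics, and a central limit theorem for their first passage
times. For word counts, normality is due to Flajolet, Szpankowski and Vall\'ee
\cite{FSV}. The limits are Gaussian because the linear term of Hoeffding's
decomposition dominates.

Janson and Szpankowski \cite{JS} let the order grow. They prove asymptotic
normality for every word when $m=o(n^{1/3})$, and for a random word when
$m=o(n^{2/5})$. They find log-normal limits for constant words, and conjecture
that for $m=o(n)$ the count is either normal or log-normal for all words, or
at least for a large class. One of their motivations is the deletion channel,
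whose mutual information is $\E(W\log W)$ with $m$ proportional to $n$. For
i.i.d.\ input and deletion probability $d\to1$, Drmota, Szpankowski and
Viswanathan \cite{DSV} bound this information by
$O\bigl((1-d)^{4/3}\log\frac1{1-d}\bigr)$ per letter. Jeong and Pernice
\cite{JP} treat the count as a polymer partition function. For uniform binary
input they show that the information rate is positive for all $d<1$, and they
bound it from above by a second moment. We know of no earlier determination of
its asymptotics as $d\to1$.

We show that these questions are governed by the parameter
\begin{equation}\label{T}
T=T_{n,m}:=\chi^2m^3/n^2 .
\end{equation}
For a typical pattern, $\log W$ is close in distribution to the solution of
the Kardar--Parisi--Zhang (KPZ) equation at time $T$, even when $T$ grows like
a small power of $n$. It follows that the threshold for normality is
$n^{2/3}$. Beyond it the Tracy--Widom distribution appears, so the conjectured
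dichotomy fails for almost all words of these lengths. We also prove that
$\E(W\log W)\sim T/12$ in the whole range $n^{2/3}\ll m\ll n$, and obtain the
asymptotic information rate of the deletion channel.

For polymers with \emph{independent} weights, convergence to the KPZ equation
by chaos expansions is due to Alberts, Khanin and Quastel \cite{AKQ1}; see
also Caravenna, Sun and Zygouras \cite{CSZ}. In that setting Krishnan and
Quastel \cite{KQ} and Ransford \cite{Ransford} obtain Tracy--Widom limits by
Lindeberg comparison with a solvable model. With independent gamma weights in
place of $h(X_i,Y_j)$, the sum \eqref{U} is the solvable strict-weak polymer
\cite{CSS,OO}. Two difficulties arise in our case. The $nm$ weights are built
from only $n+m$ random variables, so they are dependent along whole rows and
columns. Moreover, $L^2$ estimates lose a factor $e^{CT}$. We therefore cut the
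text into short blocks, make the blocks exactly independent, and exchange them
one at a time inside the logarithm. Within a block we use the argument of
Mossel, O'Donnell and Oleszkiewicz \cite{MOO}.

Section \ref{Snot} fixes notation and quotes what we need about the KPZ
equation. Section \ref{Smain} contains the theorems and Section \ref{Spf}
their proofs. Words and the deletion channel are treated in Section \ref{Sex},
and Section \ref{Sadd} lists what remains open.

\section{Some notation}\label{Snot}

We write $\varphi:=h-1$ and $\bY:=(Y_1,Y_2,\dots)$. Logarithms are natural.
The positive constants $C$ and $c$ may depend on $h$ and on the laws of $X$
and $Y$; further dependence is shown by subscripts. We say that $V_n\dto V$
\emph{given the pattern} if $\E(F(V_n)\mid\bY)\pto\E F(V)$ for every bounded
continuous $F$. Equivalently, there are sets of patterns, of probability
tending to $1$, such that $V_n\dto V$ along every sequence of fixed patterns
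taken from them. Test functions are given the value $0$ at $\log0$.

Let $\rho_t(x):=(2\pi t)^{-1/2}e^{-x^2/2t}$. For $s<t$ and $x,y\in\R$, define
a function of $k$ points $(s_l,x_l)$ with $s<s_1<\dots<s_k<t$ by
\[
g_k=g_k^{s,x;t,y}:=\frac1{\rho_{t-s}(y-x)}
\prod_{l=0}^k\rho_{s_{l+1}-s_l}(x_{l+1}-x_l),
\]
where $(s_0,x_0):=(s,x)$ and $(s_{k+1},x_{k+1}):=(t,y)$. This is the density
of a Brownian bridge at the times $s_1,\dots,s_k$. Let $\Xi$ be space-time
white noise, and let $\Xi_k(g)$ be the iterated Wiener--It\^o integral of $g$
over $s_1<\dots<s_k$. Thus $\|\Xi_k(g)\|_2=\|g\|_2$. Put
\begin{equation}\label{Z}
\cZ(s,x;t,y):=1+\sum_{k\ge1}\Xi_k(g_k),\qquad \cZ_t:=\cZ(0,0;t,0).
\end{equation}
Then $\rho_t(0)\cZ_t$ is the value at $(t,0)$ of the solution of
$\partial_tZ=\frac12\partial_x^2Z+Z\,\Xi$ with $Z(0,\cdot)=\delta_0$. Its
logarithm is the narrow wedge solution of the KPZ equation.

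For fixed times, and with $\tau:=t-s$,
\begin{equation}\label{gsup}
\int g_k^2\dd x_1\dotsm\dd x_k\le\sup_{x_1,\dots,x_k}g_k
\le\tau^{1/2}\prod_{l=0}^k(s_{l+1}-s_l)^{-1/2}.
\end{equation}
Hence $\|g_k\|_2^2\le(C\tau^{1/2})^k/\Gamma(\frac{k+1}2)$. By
hypercontractivity \cite[Chapter 5]{GHS},
\begin{equation}\label{Ztail}
\Bigl\|\sum_{l\ge k}\Xi_l(g_l)\Bigr\|_p\le C_{p,k}\,\tau^{k/4},
\qquad \tau\le1,\ p\ge2 .
\end{equation}
By scaling, the law of $\cZ_t$ is continuous in $t\ge0$, with $\cZ_0:=1$. We
use the following known results.

\begin{proposition}\label{PZ}
\leavevmode
\begin{enumerate}
\item \textup{(Alberts, Khanin and Quastel \cite{AKQ2}.)} The field $\cZ$ has
a continuous, strictly positive version, and disjoint time intervals give
independent fields. Let $0=t_0<\dots<t_B=t$ and $x_0=x_B=0$, and let $\gamma$
be the density at $t_1,\dots,t_{B-1}$ of a Brownian bridge on $[0,t]$. Then
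\[
\cZ_t=\int_{\R^{B-1}}\gamma(\bx)\prod_{b=1}^B
\cZ(t_{b-1},x_{b-1};t_b,x_b)\dd\bx .
\]
\item \textup{(Amir, Corwin and Quastel \cite{ACQ}.)} As $t\to\infty$,
$(\log\cZ_t+t/24)/(t/2)^{1/3}$ converges in distribution to the GUE
Tracy--Widom law $\mathrm{TW}$.
\item \textup{(Das and Tsai \cite{DT}.)} For every real $p>0$,
$t^{-1}\log\E\cZ_t^p\to(p^3-p)/24$ as $t\to\infty$.
\end{enumerate}
\end{proposition}

\section{Main results}\label{Smain}

\subsection{Limit theorems}

In the first theorem the test function may depend on $n$. Thus $\log W$ is
approximated to within $o(1)$, however large its mean and variance are.

\begin{theorem}\label{T1}
Let $n\to\infty$ and $1\le m=O(n^{2/3+1/1000})$. Then $\P(W=0)\to0$. If the
functions $F_n:\R\to\R$ are uniformly bounded and uniformly Lipschitz, then
\begin{equation}\label{t1}
\E\bigl(F_n(\log W)\mid\bY\bigr)-\E F_n(\log\cZ_T)\pto0 .
\end{equation}
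\end{theorem}

\begin{theorem}\label{T2}
Let $n,m\to\infty$. The following hold given the pattern.
\begin{enumerate}
\item If $T\to0$, that is, $m=o(n^{2/3})$, then
$(W-1)/(\pi T/4)^{1/4}\dto N(0,1)$.
\item If $T\to t\in(0,\infty)$, then $W\dto\cZ_t$.
\item If $T\to\infty$ and $m=O(n^{2/3+1/1000})$, then
\begin{equation}\label{tw}
\frac{\log W+T/24}{(T/2)^{1/3}}\dto\mathrm{TW}.
\end{equation}
\end{enumerate}
\end{theorem}

The three cases can be written together as
\begin{equation}\label{all}
(\log W+T/24)/\sigma\dto\zeta .
\end{equation}
Here $\sigma$ is $(\pi T/4)^{1/4}$, $1$ and $(T/2)^{1/3}$, respectively, and
$\zeta$ is a standard normal variable, $\log\cZ_t+t/24$ and a Tracy--Widom
variable.

\subsection{Renewal theory}

For given $m$, define as in \cite{Janson} the first passage time
$N_+(x):=\inf\{n\ge m:U_{n,m}>x\}$.

\begin{theorem}\label{TR}
In each case of Theorem \ref{T2}, let $x:=\binom nm e^{-T/24}$. Then, given
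the pattern,
\begin{equation}\label{tr}
\frac{N_+(x)-n}{\sigma n/m}\dto-\zeta .
\end{equation}
In case \textup{(iii)} the denominator is $(\chi^2n/2)^{1/3}$, whatever the
value of $m$.
\end{theorem}

\subsection{Information}

Use $W$ as a density to change the law of $(X_1,\dots,X_n,Y_1,\dots,Y_m)$, and
call the result the \emph{planted} law. Under it, the text is still i.i.d. A
uniformly random set of $m$ letters is kept, and each kept letter $u$
independently produces an output letter with law $h(u,v)\P(Y\in\mathrm dv)$.
By \eqref{bal}, the output is also i.i.d. The total variation distance between
the planted and the original law is $\frac12\E|W-1|$.

\begin{theorem}\label{TV}
Let $n\to\infty$ and $1\le m\le n$. Then $\frac12\E|W-1|$ tends to $0$ if
$T\to0$, to $\frac12\E|\cZ_t-1|$ if $T\to t\in(0,\infty)$, and to $1$ if
$T\to\infty$. In the last case $W\pto0$.
\end{theorem}

The mutual information between text and output under the planted law is
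\[
D(n,m):=\E(W_{n,m}\log W_{n,m}).
\]
If instead each letter is kept independently with probability $\alpha$, the
mutual information is $J_\alpha(n):=\E D(n,\Bin(n,\alpha))$. This sequence is
subadditive \cite{Dobrushin}, so the \emph{information rate}
\begin{equation}\label{rate}
R(\alpha):=\lim_{n\to\infty}J_\alpha(n)/n=\inf_{n\ge1}J_\alpha(n)/n
\end{equation}
exists.

\begin{theorem}\label{TI}
\leavevmode
\begin{enumerate}
\item As $\alpha\to0$, $R(\alpha)\sim\chi^2\alpha^3/12$.
\item If $m=o(n)$ and $T\to\infty$, then $D(n,m)\sim T/12$.
\end{enumerate}
\end{theorem}

\section{Proofs}\label{Spf}

\subsection{The chaos expansion}

A \emph{site} is a pair $e=(i,j)$ of a text index and a pattern index, and
$\varphi_e:=\varphi(X_i,Y_j)$. A \emph{chain} $\be=(e_1,\dots,e_k)$ is a
sequence of sites that increases strictly in both coordinates. We write
$|\be|:=k$ and $\varphi_\be:=\prod_l\varphi_{e_l}$. A uniformly random subset
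$\{i_1<\dots<i_m\}$ of $\{1,\dots,n\}$ defines a random \emph{path}, with sites
$(i_j,j)$. Let $a(\be)$ be the probability that the path contains $\be$.
Multiplying out in \eqref{U} gives
\begin{equation}\label{chaos}
W=1+\sum_{k\ge1}\sum_{|\be|=k}a(\be)\varphi_\be .
\end{equation}

A chain is determined by its sets of text and pattern indices. So for two
different chains, some $X_i$ or $Y_j$ occurs in exactly one factor of
$\varphi_\be\varphi_{\be'}$. By \eqref{bal}, the $\varphi_\be$ are therefore
centred and orthogonal, with $\E\varphi_\be^2=\chi^{|\be|}$.

\begin{lemma}\label{Lp}
Let $G_e$ be i.i.d.\ standard normal variables, independent of text and
pattern. For each site let $\psi_e$ be either $\varphi_e$ or $\chi^{1/2}G_e$,
and put $\psi_\be:=\prod_l\psi_{e_l}$. For $p\ge2$ and any finitely many
coefficients,
\[
\Bigl\|\sum_{|\be|=k}f(\be)\psi_\be\Bigr\|_p^2\le C_p^k\sum_{|\be|=k}f(\be)^2 .
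\]
\end{lemma}

\begin{proof}
Martingale differences satisfy $\|\sum d_r\|_p^2\le C_p\sum\|d_r\|_p^2$, by
the inequalities of Burkholder and Minkowski. Group the chains by their last
site, and write the sum as $\sum_i\sum_j\psi_{(i,j)}M_{ij}$. Here $M_{ij}$
involves only text indices below $i$ and pattern indices below $j$, so it is
independent of $\psi_{(i,j)}$. Given the pattern, the inner sums are martingale
differences in $i$. Given the text, the terms of each inner sum are martingale
differences in $j$. Hence the left side is at most
$C_p\sum_{i,j}\|M_{ij}\|_p^2$, and the lemma follows by induction on $k$.
\end{proof}

Fix any $\beta\in(0,1)$ and let $q_r(s):=\P(\Bin(r,\beta)=s)$. A uniform
$m$-subset is a Bernoulli subset conditioned on its size. Hence, for
$e_l=(i_l,j_l)$,
\begin{equation}\label{a}
a(\be)=\frac{\beta^k}{q_n(m)}\prod_{l=0}^k
q_{i_{l+1}-i_l-1}(j_{l+1}-j_l-1),
\end{equation}
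where $(i_0,j_0):=(0,0)$ and $(i_{k+1},j_{k+1}):=(n+1,m+1)$.

We need three standard estimates. First, for $\beta\le\frac12$,
\begin{equation}\label{qmax}
q_{r-1}(s)\le C(\beta r)^{-1/2},\qquad\text{and}\qquad
q_n(m)\ge c\,m^{-1/2}\ \text{ if }\beta=m/n .
\end{equation}
Second, let $\beta\le\frac14$, $\mu:=\beta r\ge1$ and $s=\mu+z\sqrt\mu$ with
$|z|\le\frac12\sqrt\mu$. Then Stirling's formula gives
\begin{equation}\label{llt}
q_r(s)=\frac1{\sqrt{2\pi\mu}}\exp\Bigl(-\frac{z^2}2
+O\Bigl(\frac{1+|z|^3}{\sqrt\mu}+\beta(1+z^2)\Bigr)\Bigr).
\end{equation}
Third, let $K_i$ be the number of elements of the random subset that are at
most $i$. By Hoeffding's inequality for sampling without replacement
\cite{Hoeffding},
\begin{equation}\label{hoef}
\P\bigl(|K_i-im/n|\ge u\bigr)\le2e^{-2u^2/m}.
\end{equation}

\begin{lemma}\label{La}
Let $1\le m\le n/2$ and $k\ge1$.
\begin{enumerate}
\item $\sum_{|\be|=k}a(\be)^2\le(CT^{1/2})^k/\Gamma(\frac{k+1}2)$.
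\item Let $\cI$ be a set of increasing $k$-tuples of text indices. The sum of
$a(\be)^2$ over the chains whose text indices form a tuple in $\cI$ is at most
$C_kT^{k/2}(|\cI|/n^k)^{1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\beta=m/n$, fix $i_1<\dots<i_k$, and let $d_l:=i_{l+1}-i_l$. By \eqref{a}
and \eqref{qmax}, $a(\be)\le C^k\beta^{k/2}n^{1/2}\prod_ld_l^{-1/2}$. The sum
of $a(\be)$ over $j_1,\dots,j_k$ is the probability that $i_1,\dots,i_k$ are
all chosen, which is at most $\beta^k$. Since $\beta^3n=T/\chi^2$,
\begin{equation}\label{asq}
\sum_{j_1,\dots,j_k}a(\be)^2\le(CT^{1/2})^k\,n^{-k}\prod_{l=0}^k(d_l/n)^{-1/2}.
\end{equation}

(i): We have $d^{-1/2}\le2[z^{d-1}](1-z)^{-1/2}$ for $d\ge1$. So the sum of
$\prod_l d_l^{-1/2}$ over $d_0+\dots+d_k=n+1$ is at most
\[
2^{k+1}[z^{n-k}](1-z)^{-(k+1)/2}
\le2^{k+1}(n+1)^{(k-1)/2}\big/\Gamma(\tfrac{k+1}2).
\]

(ii): Repeated use of $\sum_{d+d'=N}d^{r-1}d'^{\,r'-1}\le C_{r,r'}N^{r+r'-1}$,
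for $r,r'>0$, shows that $n^{-k}\sum\prod_l(d_l/n)^{-3/4}\le C_k$. Now apply
H\"older's inequality with exponents $\frac32$ and $3$ to \eqref{asq}.
\end{proof}

Lemmas \ref{Lp} and \ref{La}(i) give, for $m\le n/2$ and $p\ge2$,
\begin{align}
\E W^2&\le Ce^{CT},\label{W2}\\
\Bigl\|\sum_{|\be|\ge k}a(\be)\varphi_\be\Bigr\|_p&\le C_{p,k}T^{k/4}
\qquad\text{if }T\le1.\label{Wtail}
\end{align}

\subsection{Limit theorems}

We first prepare the proof of Theorem \ref{T1}. Put $\lambda:=n^{1/300}$, and
let $n$ be large. The hypothesis gives $T\le\lambda$. If $T<1/\lambda$, then
$W$ and $\cZ_T$ tend to $1$ in $L^2$ by \eqref{Wtail} and \eqref{Ztail}, and
the theorem is immediate. We therefore assume $1/\lambda\le T\le\lambda$, and
define
\[
\alpha:=m/n,\quad\theta:=\chi\alpha,\quad B:=\lceil\lambda^2\rceil,\quad
L:=\lambda^2,\quad\delta:=\lambda^{-25},\quad\delta':=\lambda^{-90}.
\]
Then $T=\alpha\theta^2n=\theta^2m$, and both $\alpha$ and $\theta$ are
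$O(\lambda^{-99})$.

Give the site $e=(i,j)$ the \emph{time} $t=\alpha\theta^2i$, the
\emph{position} $x=\theta(j-\alpha i)$, and the \emph{cell}
$Q_e:=(t-\alpha\theta^2,t]\times[x,x+\theta)$. The cells are disjoint, and
their area is
\begin{equation}\label{area}
\alpha\theta^3=\chi(\alpha\theta)^2 .
\end{equation}

From now on $\beta=\alpha$. Suppose that $t\ge\delta/2$ and $|x|\le7L$, and
that the integers $r$ and $s$ satisfy $\alpha\theta^2r=t+O(\alpha\theta^2)$
and $\theta(s-\alpha r)=x+O(\theta)$. Then
\begin{equation}\label{llt2}
q_r(s)=\theta\rho_t(x)\bigl(1+O(\lambda^{-40})\bigr).
\end{equation}
Indeed, \eqref{llt} applies with $\mu\ge c\lambda^{173}$ and
$|z|\le C\lambda^{29/2}$. The errors in $t$ and $x$ change $\log\rho_t(x)$ by
$O(\theta L/\delta+\alpha\theta^2L^2/\delta^2)=O(\lambda^{-72})$.

Let $n_b:=\lfloor bn/B\rfloor$ and $t_b:=\alpha\theta^2n_b$. \emph{Block} $b$
consists of the text indices in $(n_{b-1},n_b]$. Its duration
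$\tau=t_b-t_{b-1}$ satisfies
\[
c\lambda^{-3}\le\tau\le C\lambda^{-1}.
\]
Cut each block into intervals of text indices, called \emph{slabs}, with
durations between $\delta/4$ and $\delta/2$.

A site is \emph{good} if its position lies in $[-3L,3L]$ and its time is at
distance at least $\delta'$ from every endpoint of a slab. Since
$\delta'/\theta^2>3L/\theta$, a good site $(i,j)$ in the slab $(i',i'']$ has
$\alpha i'<j<\alpha i''$. This has the following consequence, which is the
purpose of the definition:
\begin{equation}\label{indep}
\text{the families $\{\varphi_e: e\text{ good}\}$ of different slabs are
independent.}
\end{equation}
A \emph{good chain} of block $b$ is a sequence of $k$ good sites, where
$1\le k\le11$, whose times $s_1,\dots,s_k$ are such that all successive
differences in $t_{b-1},s_1,\dots,s_k,t_b$ are at least $\delta$. Such a
sequence is a chain, and it has at most one site in each slab.

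Let $j_b(x):=\lfloor\alpha n_b+x/\theta\rfloor$. Let $A_b(x,y)$ be the
statistic $W$ formed from the text of block $b$ and the pattern indices in
$(j_{b-1}(x),j_b(y)]$, whenever this is defined. Denote its coefficients in
\eqref{chaos} by $a_b^{x,y}(\be)$, where the sites keep their original labels.
Suppose that $x,y\in[-L,L]$. Then the numbers $n'$ and $m'$ of text and pattern
letters satisfy $m'/n'=(1+o(1))\alpha$, so $T_{n',m'}=(1+o(1))\tau$. We compare
$A_b$ with
\[
\widehat A_b(x,y):=1+\sum_{\be\text{ good}}a_b^{x,y}(\be)\varphi_\be
\qquad\text{and}\qquad A_b^*(x,y):=\cZ(t_{b-1},x;t_b,y).
\]

\begin{lemma}\label{Lk}
Let $x,y\in[-L,L]$ and $1\le k\le11$. Write $a=a_b^{x,y}$ and
$g_k=g_k^{t_{b-1},x;t_b,y}$. The following quantities are $O(\lambda^{-6})$,
uniformly in $b$, $x$ and $y$:
\begin{enumerate}
\item the sum of $a(\be)^2$ over the chains of length $k$ that are not good;
\item the sum of $a(\be)^2$ over the chains of length $k$ that meet a given
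slab;
\item $\|\tilde a_k-g_k\|_2^2$, where $\tilde a_k:=a(\be)/(\alpha\theta)^k$ on
$Q_{e_1}\times\dots\times Q_{e_k}$ for each good chain $\be$ of length $k$, and
$\tilde a_k:=0$ elsewhere.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): The proportion of $k$-tuples of text indices in the block that violate a
condition on times is $O(\delta/\tau+\delta'/\delta)=O(\lambda^{-22})$. By
Lemma \ref{La}(ii), the corresponding chains contribute $O(\lambda^{-7})$.
Every other chain that is not good has a position outside $[-3L,3L]$. Since
$\theta^2m'\le1$, \eqref{hoef} shows that the path reaches such a position with
probability at most $2ne^{-L^2}$. As $a(\be)^2\le a(\be)$, these chains
contribute at most $2n^{k+1}e^{-L^2}$.

(ii): The proportion of tuples that meet a given slab is
$O(\delta/\tau)=O(\lambda^{-22})$, so Lemma \ref{La}(ii) applies again.

(iii): For a good chain, \eqref{llt2} applies to every factor in \eqref{a},
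including the denominator. Hence $\tilde a_k=g_k(1+O(\lambda^{-40}))$ on the
cells of good chains. Off these cells, one of three things happens: some time
is within $2\delta'$ of an endpoint of a slab, some time difference is less
than $2\delta$, or some position lies outside $[-2L,2L]$. The first two cases
cover a proportion $O(\lambda^{-22})$ of the time tuples. By \eqref{gsup} and
H\"older's inequality, as in Lemma \ref{La}(ii), they contribute
$O(\lambda^{-7})$ to $\int g_k^2$. In the third case, bound one factor $g_k$
by its supremum in \eqref{gsup} and integrate the other. The Gaussian tail
bound gives a contribution $O(e^{-L^2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
\step1\emph{Two copies.}
Let $(X_i')$ be an independent copy of the text, used with the \emph{same}
pattern. Let $\Xi$ and $\Xi'$ be independent white noises, independent of
everything else. In this proof a prime on a random quantity, or on $\nu$ or
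$f$ below, refers to the second copy. Call $F:\R^2\to\R$ \emph{smooth} if $F$
and its partial derivatives of order at most three are bounded by a constant
independent of $n$. We shall prove that, uniformly over smooth $F$,
\begin{equation}\label{goal}
\E F(\log W,\log W')-\E F(\log\cZ_T,\log\cZ_T')\to0 .
\end{equation}
This suffices. After convolution with a narrow bump function we may assume that
the $F_n$ have three uniformly bounded derivatives. The choices $F=F_n(u)$ and
$F=F_n(u)F_n(u')$ then show that the left side of \eqref{t1} tends to $0$ in
$L^2$.

\step2\emph{Product formulas.}
Split the paths according to the numbers $K_{n_b}$. For
$\bx=(x_1,\dots,x_{B-1})$ and $x_0=x_B=0$, let $\varpi(\bx)$ be
$\theta^{-(B-1)}$ times the probability that $K_{n_b}=j_b(x_b)$ for all $b$.
Then $\varpi$ is a probability density. With $\gamma$ as in Proposition
\ref{PZ}(i),
\[
W=\int\varpi(\bx)\prod_{b=1}^BA_b(x_{b-1},x_b)\dd\bx,\qquad
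\cZ_T=\int\gamma(\bx)\prod_{b=1}^BA_b^*(x_{b-1},x_b)\dd\bx .
\]
For each fixed $\bx$, both products consist of independent factors with mean
$1$. Let $W_\cR$ and $V^*$ be the two integrals restricted to
$\cR:=[-L,L]^{B-1}$. By \eqref{hoef} and the Gaussian tail bound, both $\varpi$
and $\gamma$ give the complement of $\cR$ mass at most
$2Be^{-L^2/T}\le e^{-3\lambda}$. By Markov's inequality, with probability
tending to $1$,
\begin{equation}\label{out}
0\le W-W_\cR\le e^{-2\lambda},\qquad 0\le\cZ_T-V^*\le e^{-2\lambda}.
\end{equation}
The probability that defines $\varpi$ is
$\prod_bq_{n_b-n_{b-1}}\bigl(j_b(x_b)-j_{b-1}(x_{b-1})\bigr)/q_n(m)$. So
\eqref{llt2} gives
\begin{equation}\label{pig}
\varpi=\gamma\cdot\bigl(1+O(B\lambda^{-40})\bigr)\qquad\text{on }\cR .
\end{equation}

\step3\emph{Independent blocks.}
Let $x,y\in[-L,L]$. By Lemma \ref{Lp}, Lemma \ref{Lk}(i) and \eqref{Wtail} with
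$k=12$ and $k=1$,
\[
\|A_b(x,y)-\widehat A_b(x,y)\|_p\le C_p\lambda^{-3},\qquad
\|\widehat A_b(x,y)-1\|_p\le C_p\lambda^{-1/4}.
\]
These variables depend on $(b,x,y)$ only through $(b,j_{b-1}(x),j_b(y))$, which
takes at most $n^3$ values. Choose $p$ with $\lambda^{p/4}\ge n^5$. Then, with
probability $1-O(n^{-2})$, we have simultaneously for all $b$, $x$ and $y$
\begin{equation}\label{sup}
|A_b-\widehat A_b|\le\lambda^{-5/2},\qquad|\widehat A_b-1|\le\tfrac12 .
\end{equation}
Let $\widetilde A_b:=\widehat A_b$ if $|\widehat A_b-1|\le\frac12$ on all of
$[-L,L]^2$, and let $\widetilde A_b:=1$ otherwise. The pairs of positive random
functions $(\widetilde A_b,\widetilde A_b')$ are independent for different $b$,
by the argument for \eqref{indep}. Put
\[
V:=\int_\cR\gamma(\bx)\prod_{b=1}^B\widetilde A_b(x_{b-1},x_b)\dd\bx .
\]
Since $B\lambda^{-5/2}\to0$, \eqref{pig} and \eqref{sup} yield
\begin{equation}\label{WV}
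W_\cR/V\pto1 .
\end{equation}

\step4\emph{One block.}
Fix $b$ and two probability measures $\nu,\nu'$ on $[-L,L]^2$, and write
$\nu A:=\int A\dd\nu$. We claim that for smooth $\Phi$, uniformly in $b$, $\nu$
and $\nu'$,
\begin{equation}\label{one}
\E\Phi(\nu\widehat A_b,\nu'\widehat A_b')-\E\Phi(\nu A_b^*,\nu'A_b^{*\prime})
=O(\lambda^{-3}).
\end{equation}
We have $\nu\widehat A_b=1+\sum_{\be\text{ good}}f(\be)\varphi_\be$ with
$f(\be):=\int a_b^{x,y}(\be)\dd\nu(x,y)$. For a slab $s$, let $w_s$ be the sum
of $f(\be)^2+f'(\be)^2$ over the good chains that meet $s$. By Jensen's
inequality and Lemmas \ref{Lk}(ii) and \ref{La}(i),
\[
\max_sw_s=O(\lambda^{-6}),\qquad\sum_sw_s=O(1).
\]

Let $G_e:=\Xi(Q_e)/(\alpha\theta^3)^{1/2}$. One slab at a time, replace the
variables $(\varphi_e,\varphi_e')$ at the good sites by $\chi^{1/2}(G_e,G_e')$.
When slab $s$ is replaced, the argument of $\Phi$ has the form $M+\Delta$. Here
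$M$ does not involve the slab, and $\Delta$ is linear in the variables of the
slab, with coefficients that depend only on the other slabs. Both the old and
the new variables are independent of the other slabs. Both are centred and
uncorrelated, with variance $\chi$; note that $\E\varphi_e\varphi'_e=0$ by
\eqref{bal}. Hence the terms of order at most two in the Taylor expansion of
$\Phi$ at $M$ have the same expectation before and after. By Lemma \ref{Lp},
$\E|\Delta|^3\le Cw_s^{3/2}$ in both cases. The total change is thus
$O(\sum_sw_s^{3/2})=O(\lambda^{-3})$.

By \eqref{area}, the replacements turn $\widehat A_b(x,y)$ into
$1+\sum_{k\le11}\Xi_k(\tilde a_k)$. By Lemma \ref{Lk}(iii) and \eqref{Ztail},
its $L^2$ distance from $A_b^*(x,y)$ is
$O(\lambda^{-3}+\tau^3)=O(\lambda^{-3})$. Minkowski's inequality gives the same
bound after integration against $\nu$, and \eqref{one} follows.

\step5\emph{Exchanging the blocks.}
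Let $V_b$ be defined as $V$, but with $\widetilde A_r$ replaced by $A_r^*$ for
all $r>b$. Thus $V_B=V$ and $V_0=V^*$. Condition on all blocks except $b$, in
both copies. Since all factors are positive,
\[
V_b=\Lambda\cdot\nu\widetilde A_b,\qquad V_{b-1}=\Lambda\cdot\nu A_b^*,
\]
where the number $\Lambda>0$ and the probability measure $\nu$ on $[-L,L]^2$
are determined by the conditioning. The same holds for the second copy.

Fix a bounded function $\omega$ with three bounded derivatives that equals
$\log$ on $[\frac12,\frac32]$. If $F$ is smooth, then so is
\[
\Phi(u,u'):=F\bigl(\log\Lambda+\omega(u),\ \log\Lambda'+\omega(u')\bigr),
\]
with bounds that do not depend on $\Lambda$ or $\Lambda'$. We always have
$\nu\widetilde A_b\in[\frac12,\frac32]$, and $\widetilde A_b=\widehat A_b$ with
probability $1-O(n^{-2})$. By \eqref{Ztail} with $p=12$ and Minkowski's
inequality, $\P(|\nu A_b^*-1|>\frac12)=O(\tau^3)=O(\lambda^{-3})$. Hence
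\eqref{one} gives
\[
\E F(\log V_b,\log V_b')-\E F(\log V_{b-1},\log V_{b-1}')=O(\lambda^{-3}).
\]
Summing over the $B$ blocks,
\begin{equation}\label{VV}
\E F(\log V,\log V')-\E F(\log V^*,\log V^{*\prime})=O(\lambda^{-1}).
\end{equation}

\step6\emph{Conclusion.}
Since $T\le\lambda$, we have $\P(\cZ_T\ge e^{-\lambda})\to1$. Along
subsequences with $T\to\infty$ this follows from Proposition \ref{PZ}(ii).
Along subsequences where $T$ converges, it follows from positivity and the
continuity of the law of $\cZ_t$. Thus $V^*/\cZ_T\pto1$ by \eqref{out}.

Now apply \eqref{VV} to a smooth $F\ge0$ that equals $1$ for $u\le-\lambda-2$
and $0$ for $u\ge-\lambda-1$. This gives $\P(V\le e^{-\lambda-2})\to0$. So
$W/V\pto1$ by \eqref{out} and \eqref{WV}, and in particular $\P(W=0)\to0$. The
same holds for the second copy, and \eqref{goal} follows from \eqref{VV}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
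Part (ii) follows from Theorem \ref{T1} and the continuity of the law of
$\cZ_t$. For (iii), take $F_n(u):=F\bigl((u+T/24)/(T/2)^{1/3}\bigr)$ with $F$
bounded and Lipschitz, and use Proposition \ref{PZ}(ii).

For (i), let $\alpha:=m/n$. Let $a=(a(i,j))$ be the matrix of coefficients of
single sites, and write $\|\cdot\|$ for the Hilbert--Schmidt norm. By
\eqref{Wtail},
\[
W-1=\sum_{i=1}^n\xi_i+O_{L^2}(T^{1/2}),\qquad
\xi_i:=\sum_ja(i,j)\varphi(X_i,Y_j).
\]
Suppose that $i/n\to s\in(0,1)$ and $j=\alpha i+z\sqrt m$ with $z$ bounded.
Then \eqref{a} and \eqref{llt} give
$a(i,j)\sim\alpha m^{-1/2}\rho_{s(1-s)}(z)$. Large $|z|$ are controlled by
\eqref{qmax} and by \eqref{hoef}, applied conditionally on $i$ being chosen.
Hence $\sum_ja(i,j)^2\sim\alpha^2(4\pi ms(1-s))^{-1/2}$. Values of $i/n$ near
$0$ and $1$ are controlled by Lemma \ref{La}(ii). Summing over $i$,
\begin{equation}\label{var}
\chi\|a\|^2\sim\tfrac12\sqrt\pi\,\chi\alpha\sqrt m=(\pi T/4)^{1/2}.
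\end{equation}
In particular, the $L^2$ error above is $o(\|a\|)$.

The row sums of $a$ are $\alpha$ and its column sums are $1$. By Schur's test,
its operator norm is at most $\alpha^{1/2}$. Since $m\to\infty$, \eqref{var}
gives
\begin{equation}\label{schur}
\|aa^{\mathsf T}\|^2=\|a^{\mathsf T}a\|^2\le\alpha\|a\|^2=o(\|a\|^4).
\end{equation}
Given $\bY$, the $\xi_i$ are independent and centred. Their total variance is
\[
\sum_{j,j'}(a^{\mathsf T}a)_{jj'}\,\kappa(Y_j,Y_{j'}),\qquad
\kappa(v,v'):=\E\varphi(X,v)\varphi(X,v').
\]
The variables $\kappa(Y_j,Y_j)-\chi$ and $\kappa(Y_j,Y_{j'})$, $j<j'$, are
centred and orthogonal. So the total variance has mean $\chi\|a\|^2$ and
variance $O(\|a^{\mathsf T}a\|^2)$. Moreover, by Lemma \ref{Lp},
\[
\sum_i\E\xi_i^4\le C\sum_i\Bigl(\sum_ja(i,j)^2\Bigr)^2
\le C\|aa^{\mathsf T}\|^2 .
\]
By \eqref{var} and \eqref{schur}, the conditions of Lyapunov's central limit
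theorem hold in probability given $\bY$. This proves (i).
\end{proof}

\subsection{Renewal theory}

\begin{proof}[Proof of Theorem \ref{TR}]
Fix $s\in\R$ and let $k:=\lfloor s\sigma n/m\rfloor$. In all three cases
$\sigma n/m\to\infty$ and $k=o(n)$. Therefore
\[
\log\Bigl(\binom{n+k}m\Big/\binom nm\Bigr)=(1+o(1))\frac{km}n=(s+o(1))\sigma .
\]
Also, $T_{n+k,m}-T=O(T|k|/n)=o(\sigma)$. Since $h\ge0$, $U_{n,m}$ is
nondecreasing in $n$. Hence $N_+(x)\le n+k$ if and only if $U_{n+k,m}>x$, which
can be written
\[
(\log W_{n+k,m}+T_{n+k,m}/24)/\sigma>-s+o(1).
\]
By \eqref{all}, the conditional probability of this event tends to
$\P(-\zeta\le s)$ at every continuity point $s$.
\end{proof}

\subsection{Information}

Deleting a uniformly random output letter turns the planted law for $m$ into
the planted law for $m-1$, and does the same to the original law. By the data
processing inequality,
\begin{equation}\label{mono}
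\E|W_{n,m}-1|\text{ and }D(n,m)\text{ are nondecreasing in }m.
\end{equation}

\begin{proof}[Proof of Theorem \ref{TV}]
The case $T\to0$ follows from \eqref{Wtail}. The case $T\to t$ follows from
Theorem \ref{T2}(ii), since \eqref{W2} gives uniform integrability. If
$T\to\infty$, then \eqref{mono} gives $\liminf\E|W-1|\ge\E|\cZ_t-1|$ for every
$t$. As $t\to\infty$ we have $\cZ_t\pto0$ by Proposition \ref{PZ}(ii), so
$\E|\cZ_t-1|=2\E(1-\cZ_t)^+\to2$. Thus $\E(1-W)^+=\frac12\E|W-1|\to1$, which
means that $W\pto0$.
\end{proof}

Put $\cD(t):=\E(\cZ_t\log\cZ_t)$.

\begin{lemma}\label{LD}
\leavevmode
\begin{enumerate}
\item $\cD(t)/t\to1/12$ as $t\to\infty$.
\item $D(n,m)\le C(1+T)$ and $J_\alpha(n)\le C(1+\alpha^3n)$.
\item If $\alpha\to0$ and $\chi^2\alpha^3n\to t\in(0,\infty)$, then
$J_\alpha(n)\to\cD(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): The function $p\mapsto\log\E\cZ_t^p$ is convex. At $p=1$ it has value $0$
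and derivative $\cD(t)$. So, for $0<s<1$,
\[
-s^{-1}\log\E\cZ_t^{1-s}\le\cD(t)\le s^{-1}\log\E\cZ_t^{1+s}.
\]
Divide by $t$, apply Proposition \ref{PZ}(iii), and let $s\to0$.

(ii): By Jensen's inequality, $D(n,m)\le\log\E W^2$. For $m\le n/2$, use
\eqref{W2}. For $m>n/2$, use $\E W^2\le(1+\chi)^m$ and $m\le CT$. The second
bound follows because $\E\Bin(n,\alpha)^3\le C(1+\alpha n)^3$.

(iii): By Theorem \ref{T2}(ii) and \eqref{W2}, $D(n,m)\to\cD(t)$ whenever
$T\to t$. For $m\sim\Bin(n,\alpha)$ we have $T_{n,m}\pto t$, and $T_{n,m}$ is
bounded in $L^2$. By (ii), the variables $D(n,m)$ are uniformly integrable.
\end{proof}

The next lemma bounds the rate from both sides by quantities that involve at
most two blocks. The upper bound, obtained by revealing block boundaries, is
standard \cite{Dobrushin,FD}.

\begin{lemma}\label{LJ}
If $\alpha\le\frac12$ and $\alpha N\ge1$, then
\[
J_\alpha(2N)-J_\alpha(N)-C\le N R(\alpha)\le J_\alpha(N).
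\]
\end{lemma}

\begin{proof}
The upper bound is part of \eqref{rate}. Write $J=J_\alpha$, and denote mutual
information by $I$ and entropy by $H$. Send a text $\bX$ consisting of $B$
blocks of length $N$, and in this proof let $\bY$ be the output. Let $c_b$ be
the number of letters kept from the first $b$ blocks, and let
$\mathbf c:=(c_1,\dots,c_B)$.

The pair $(\bY,\mathbf c)$ is equivalent to the $B$ separate outputs, so
$I(\bX;\bY,\mathbf c)=BJ(N)$. Also, $c_B$ is the length of $\bY$, and $\bY$ is
independent of $\mathbf c$ given $c_B$. By the chain rule,
\begin{equation}\label{cuts}
BJ(N)-J(BN)=I(\bX;\mathbf c\mid\bY)=I(\mathbf c;\bX,\bY\mid c_B).
\end{equation}
The last term is $\sum_{b<B}I(c_b;\bX,\bY\mid c_{<b},c_B)$, and
\begin{align*}
I(c_b;\bX,\bY\mid c_{<b},c_B)&\le I(c_b;\bX,\bY,c_{>b}\mid c_{<b})\\
&=I(c_b;c_{>b}\mid c_{<b})+I(c_b;\bX,\bY\mid c_{\ne b}).
\end{align*}

Since $\mathbf c$ has i.i.d.\ binomial increments, the first term on the right
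equals $H(\Bin(2N,\alpha))-H(\Bin(N,\alpha))$. This is at most $C$. Indeed, an
integer variable with variance $v$ has entropy at most
$\frac12\log(2\pi e(v+\frac1{12}))$, while \eqref{qmax} gives
$H(\Bin(N,\alpha))\ge\frac12\log(\alpha N)-C$.

For the second term, note that given $c_{\ne b}$, the inputs and outputs of the
other blocks are independent of blocks $b$ and $b+1$. So this term equals
$2J(N)-J(2N)$, by \eqref{cuts} with $B=2$. Altogether,
\[
J(BN)\ge BJ(N)-(B-1)\bigl(C+2J(N)-J(2N)\bigr).
\]
Divide by $B$ and let $B\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TI}]
(i): Fix $t>0$ and let $N:=\lceil t/(\chi^2\alpha^3)\rceil$. By Lemmas \ref{LJ}
and \ref{LD}(iii),
\[
\frac{\cD(2t)-\cD(t)-C}t
\le\liminf_{\alpha\to0}\frac{R(\alpha)}{\chi^2\alpha^3}
\le\limsup_{\alpha\to0}\frac{R(\alpha)}{\chi^2\alpha^3}\le\frac{\cD(t)}t .
\]
By Lemma \ref{LD}(i), both bounds tend to $1/12$ as $t\to\infty$.

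(ii): With $N$ as above, \eqref{rate}, subadditivity and Lemma \ref{LD}(ii)
give
\[
nR(\alpha)\le J_\alpha(n)\le(n/N)J_\alpha(N)+C(1+t).
\]
Hence $J_\alpha(n)\sim\chi^2\alpha^3n/12$ whenever $\alpha\to0$ and
$\alpha^3n\to\infty$. Now fix $s\in(0,1)$ and put $\alpha_\pm:=(1\pm s)m/n$. By
\eqref{mono}, and because $D(n,\cdot)\le Cn$,
\begin{align*}
J_{\alpha_+}(n)&\ge D(n,m)\P\bigl(\Bin(n,\alpha_+)\ge m\bigr),\\
J_{\alpha_-}(n)&\le D(n,m)+Cn\P\bigl(\Bin(n,\alpha_-)>m\bigr).
\end{align*}
The first probability tends to $1$. The second is at most $e^{-cs^2m}$, which
is $o(1/n)$ since $m\gg n^{2/3}$. So all limit points of $12D(n,m)/T$ lie in
$[(1-s)^3,(1+s)^3]$. Let $s\to0$.
\end{proof}

\section{Examples and applications}\label{Sex}

\begin{example}[Words]\label{Eword}
In the setting of Remark \ref{Rword}, let $Z_w$ be the number of occurrences of
a word $w$ of length $m$ in a random text of length $n$. Then
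$T=(|\cA|-1)^2m^3/n^2$, whatever the letter probabilities are. By Theorem
\ref{T2}(i), $Z_w$ is asymptotically normal for typical $w$ when
$m=o(n^{2/3})$. This improves the range $o(n^{2/5})$ of \cite{JS}. By Theorem
\ref{TV}, $Z_w/\E Z_w$ tends to $0$ in probability for typical $w$ when
$m\gg n^{2/3}$.

For uniform binary letters and $n^{2/3}\ll m\le n^{2/3+1/1000}$, all but a
fraction $o(1)$ of the words satisfy
\begin{equation}\label{bin}
\frac{\log Z_w-\log\binom nm+m\log2+m^3/(24n^2)}{m/(2n^2)^{1/3}}
\dto\mathrm{TW}.
\end{equation}
By the convergence of types theorem, $Z_w$ is then not asymptotically
log-normal. Nor is it asymptotically normal. A nonnegative asymptotically
normal variable is $1+o(1)$ times its centring constant in probability, whereas
the denominator in \eqref{bin} tends to infinity. Hence the dichotomy
conjectured in \cite{JS} fails for almost all words of these lengths.
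\end{example}

\begin{example}[Recognizing a subsequence]
We are shown a random text of length $n$ and a word of length $m$. The word is
either a uniformly chosen subsequence of the text or independent of it. By
Theorem \ref{TV}, the two cases can be told apart with vanishing error
probability if and only if $m/n^{2/3}\to\infty$.
\end{example}

\begin{example}[The deletion channel]
Send i.i.d.\ letters with $q\ge2$ possible values through the channel that
deletes each letter independently with probability $d$. By Theorem \ref{TI}(i),
the information rate in nats per input letter is
\begin{equation}\label{del}
\bigl(1+o(1)\bigr)\frac{(q-1)^2}{12}(1-d)^3\qquad\text{as }d\to1 .
\end{equation}
The constant is the same for every fixed input distribution of full support.
For $q=2$, \eqref{del} is about $0.120(1-d)^3$ bits. The capacity of the binary
channel is at least $(1-d)/9$ bits \cite{MD}, so i.i.d.\ inputs fall short of
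it by a factor of order $(1-d)^2$.

Suppose in addition that the input is uniform on $\{\pm1\}$ and that each
surviving bit is flipped with probability $r\ne\frac12$. Then
$h(u,v)=1+(1-2r)uv$, and the rate is $(1+o(1))(1-2r)^4(1-d)^3/12$.
\end{example}

\section{Further comments and open problems}\label{Sadd}

\begin{remark}
The exponent $1/1000$ has not been optimized, but our method does not give
\eqref{tw} for all $m=o(n)$, and we do not expect it to hold there. The
following argument is only a heuristic. With $\alpha=m/n$, the KPZ correlation
length corresponds to about $1/\alpha$ pattern letters. The effective strength
of the noise should therefore have relative fluctuations of order
$(\alpha m)^{-1/2}$. Through the term $T/24$, these would add a Gaussian term
of size $T(\alpha m)^{-1/2}$, which overtakes $T^{1/3}$ at $m\asymp n^{5/6}$.
We conjecture that \eqref{tw} holds for $n^{2/3}\ll m\ll n^{5/6}$, and that $W$
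is asymptotically log-normal for $n^{5/6}\ll m\ll n$.
\end{remark}

\begin{remark}
Theorem \ref{TI}(ii) gives the mean of $\log W$ under the planted law for all
$n^{2/3}\ll m\ll n$. Under the original law we expect $T^{-1}\log W\pto-1/24$
in the same range, but we have proved this only in the range of Theorem
\ref{T2}(iii). For polymers with independent weights, the corresponding
high-temperature asymptotics of the free energy are due to Nakashima
\cite{Nakashima}.
\end{remark}

\begin{remark}
Of the two conditions in \eqref{bal}, $\E h(X,v)=1$ is only a normalization.
The other is a real restriction. For words, it says that pattern and text have
the same letter frequencies. When the frequencies differ, the linear term in
$W$ has variance of order $m^2/n$; see \cite{JS}.
\end{remark}

\begin{remark}
The product form of the kernel is used throughout. It would be interesting to
have a theory of growing order for other kernels in \cite{Janson}, in
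particular for the number of occurrences of a typical permutation of length $m$
as a pattern in a random permutation.
\end{remark}

\end{document}
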